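\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\dif}{\mathrm d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sj}{\mathsf j}
\newcommand{\sm}{\mathsf m}
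\newcommand{\sE}{\mathsf E}
\newcommand{\ot}{\mathbin{\mathring\otimes}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Navier--Stokes equations with critical noise]{The 3D Stochastic Navier--Stokes Equations with Critical Noise: Weak Coupling Limit and the Cube-Root Law for the Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes equations on $\T^d$, $d=3,4$, driven by $(-\Delta)^{\fa/2}$ applied to space-time white noise, at the scaling-critical exponent $\fa=2-\frac d2$. The noise is cut off at frequency $N$ and the nonlinearity is multiplied by $\hat\lambda/\sqrt{\log N}$. For small $\hat\lambda$ we prove that the solutions stay smooth with probability tending to one. They converge in probability to the solution of the stochastic Stokes equations with the same noise and a larger viscosity, equal to $(1+\frac{6\pi}5\hat\lambda^2)^{1/3}$ when $d=3$. We also determine the viscosity felt at every intermediate frequency $N^\theta$. This confirms, in the critical case at weak coupling, the renormalization group prediction of Forster--Nelson--Stephen, DeDominicis--Martin and Yakhot--Orszag. No invariant measure is used. The proof is a nonperturbative iteration over scales, in which Gaussian concentration replaces diagrammatic estimates.
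\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the randomly forced Navier--Stokes system on $\T^d=(\R/2\pi\mathbb Z)^d$,
\begin{equation}\label{sns}
\dif u+\lambda\dv(u\otimes u)\,\dif t+\nabla p\,\dif t=\Delta u\,\dif t+(-\Delta)^{\fa/2}\dif B_t,\qquad \dv u=0,
\end{equation}
where $B$ is a divergence-free cylindrical Wiener process and $\lambda>0$. Solutions of the linear equation have regularity just below $1-\frac d2-\fa$, while the Navier--Stokes scaling preserves regularity $-1$. Hence \eqref{sns} is subcritical if $d+2\fa<4$ and critical if $d+2\fa=4$.

In the subcritical range, the case $d=2$, $\fa=0$ was solved by Da Prato and Debussche \cite{DPD02}; see \cite{HR24,HZ25} for arguments that avoid the Gaussian invariant measure. For $d=3$, $\fa=0$, Zhu and Zhu \cite{ZZ15} obtained local solutions through the theories of \cite{Hai14,GIP15}, and Hofmanov\'a, Zhu and Zhu \cite{HZZ23} obtained non-unique global ones. L\"u and Zhu \cite{LZ24} studied the family \eqref{sns} for $d=2$, $0\le\fa<\frac13$, and built infinitely many stationary solutions by convex integration. These works begin by subtracting finitely many explicit stochastic objects. The number required tends to infinity as $\fa$ approaches its critical value, where this approach stops.

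The critical value is the one that matters most in physics. The renormalization group theory of stirred fluids, due to Forster, Nelson and Stephen \cite{FNS77}, DeDominicis and Martin \cite{DM79}, and Yakhot and Orszag \cite{YO86}, is an expansion in $\varepsilon=4-d-2\fa$. It predicts that the forcing at frequencies above $K$ acts on larger scales as a viscosity $\nu(K)$, with
\begin{equation}\label{YO}
-K\frac{\dif\nu}{\dif K}=\frac{\fb_d\,\lambda^2K^{-\varepsilon}}{3\nu^2},\qquad \fb_d:=\frac{3(d-1)}{4(d+2)}|\mathbb S^{d-1}|.
\end{equation}
At $\varepsilon=0$, the cube of the viscosity grows in proportion to the number of forced octaves. A finite correction with cutoff $N$ therefore requires $\lambda^2\simeq1/\log N$.

Rigorous results at or above criticality concern $\fa=1$, where spatial white noise is invariant. This case is critical for $d=2$; see Cannizzaro and Kiedrowski \cite{CK24} and Kotitsas, Romito, Yang and Zhu \cite{KRYZ25}. Like the results on the anisotropic KPZ and Burgers equations \cite{CET23,CGT24,CMT25}, they analyze the generator in the Fock space of the invariant measure. Other critical problems have been solved through the Cole--Hopf transform \cite{CSZ20}, through a maximum principle combined with a tree expansion \cite{GRZ23}, or in a linear setting \cite{ABK24}. Eddy viscosity has also been derived for fluids advected by a prescribed random field \cite{FL21,DH26}. For \eqref{sns} with $d\ge3$ at the critical exponent, none of these structures is available. The advecting field is the solution itself, there is no known invariant measure, and even the existence of a smooth solution up to time one is in question.

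Here we solve the weak coupling problem for $d=3$, $\fa=\frac12$ and for $d=4$, $\fa=0$. The second case is that of space-time white noise. As far as we know, this is the first proof of \eqref{YO} for a power-law forcing out of equilibrium.

\subsection{Main results}
From now on $d\in\{3,4\}$ and $\fa=2-\frac d2$. The torus carries normalized measure. We write $\PP$ for the Leray projection and $\PP_k$ for its symbol. Let $B=\sum_{k\ne0}B_ke^{ik\cdot x}$, with $B_{-k}=\overline{B_k}$ and $\E[B_k(t)\otimes B_{k'}(t)]=t\,\mathbf 1_{k+k'=0}\PP_k$. Let $B^N$ be the sum over $|k|\le N$.

Fix a smooth, mean-zero, divergence-free $u_0$. Let $u^N$ be the maximal smooth solution of
\begin{equation}\label{snsN}
\dif u^N+\lambda_N\PP\dv(u^N\otimes u^N)\,\dif t=\Delta u^N\dif t+(-\Delta)^{\fa/2}\dif B^N_t,\qquad\lambda_N=\frac{\hat\lambda}{\sqrt{\log N}},
\end{equation}
with $u^N(0)=u_0$. For $\nu>0$, let $Z^\nu$ solve $\dif Z^\nu=\nu\Delta Z^\nu\dif t+(-\Delta)^{\fa/2}\dif B_t$ with $Z^\nu(0)=u_0$. Finally, set
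\[
\nu(\theta)=\big(1+\fb_d(1-\theta)\hat\lambda^2\big)^{1/3},\qquad \fb_3=\tfrac{6\pi}5,\quad\fb_4=\tfrac{3\pi^2}4.
\]

\begin{theorem}\label{thm1}
There are $\hat\lambda_0,c>0$, depending only on $d$, such that for all $\hat\lambda\in(0,\hat\lambda_0)$ and $T,\kappa>0$:

$(1)$ for large $N$, the solution $u^N$ exists on $[0,T]$ with probability at least $1-N^{-c/\hat\lambda^2}$;

$(2)$ $u^N\to Z^{\nu(0)}$ in probability in $C([0,T];C^{-1-\kappa})$ as $N\to\infty$.
\end{theorem}

The second result identifies the viscosity at each mesoscopic scale.

\begin{theorem}\label{thm2}
Let $\hat\lambda\in(0,\hat\lambda_0)$, $\theta\in(0,1)$, $L=N^\theta$ and $\varphi\in C_c^\infty(\R^d\setminus\{0\})$. For every $t>0$ and $x\in\T^d$,
\[
L^{-1}\varphi(D/L)\big(u^N-Z^{\nu(\theta)}\big)(t,x)\to0\quad\text{in probability}.
\]
\end{theorem}

The normalization is the natural one, since the second moment of $L^{-1}\varphi(D/L)Z^\nu(t,x)$ tends to $\frac{d-1}{2\nu}\int|\varphi|^2|k|^{2-d}\dif k$.

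\begin{remark}
We do not treat large $\hat\lambda$. Each octave typically has Reynolds number of order $\lambda_N$, but its maximum over space-time is of order $\hat\lambda$. For large $\hat\lambda$ one therefore meets the regularity problem for large data. Nor do we make any claim about \eqref{YO} for $\varepsilon>0$.
\end{remark}

The proof eliminates the frequencies from the top down, in steps of a fixed ratio $M$. What remains at frequency $M^j$ is a random holomorphic functional $F_j$, which gives the Reynolds stress in terms of the slower part of the velocity. Effective forces of this kind were introduced for subcritical SPDEs by Kupiainen \cite{Kup16} and Duch \cite{Duc21}. A nonperturbative iteration for random walks in random environment goes back to Bricmont and Kupiainen \cite{BK91}.

The linear part of one step contracts in two ways. In a supremum norm, it contracts modulo four Taylor coefficients of $F_j$, which we call jets. In a norm that is square summable over space-time, it contracts outright, because $d\ge3$. The second property bounds the Malliavin derivative of $F_j$ uniformly in the number of steps. Gaussian concentration then controls the jets. The idea of estimating stochastic objects through their Malliavin derivatives comes from \cite{LOTT24,HS24}; here it is applied to the whole nonlinear functional.

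Only the means of two jets survive, namely a viscosity tensor and the coefficient of the nonlinearity. They move by $O(1/\log N)$ per step, and a second-order computation identifies this motion. A technical obstacle is that the contraction needs more than $\frac12$ of a time derivative on the slow field. We obtain it by decomposing the noise in time as well as in space.

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{s2} introduces the norms, and Section \ref{s3} decomposes the equation and the noise. Section \ref{s4} states the two main propositions. Section \ref{s5} contains the deterministic estimates for one step. The propositions are proved in Sections \ref{s6} and \ref{s7}, and the theorems in Section \ref{s8}. The second-order computation is in Appendix \ref{sA}.

\section{Preliminaries}\label{s2}

We may take $T\in\mathbb N$. Let $M\ge16$ be an integer, put $K_j=M^j$, and define $n$ by $K_{n-1}<N\le K_n$. We fix $\alpha=\frac35$ and $\beta=\frac23$. Until $M$ is chosen in Section \ref{s6}, constants $C$ depend only on $d$, while $C_M$ may also depend on $M$. No constant depends on $j$, $N$, $T$ or $\hat\lambda$ unless this is indicated.

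\subsection{Function spaces}
For $z=(t,x)$ and $z'=(t',x')$ in $\mathbb D=[0,T]\times\T^d$, set
\[
|z-z'|=|t-t'|^{1/2}+\operatorname{dist}(x,x'),\qquad\omega_j(z,z')=\exp\big(-(K_j|z-z'|)^{1/2}\big).
\]
Then $\omega_j(z,z')\omega_j(z',z'')\le\omega_j(z,z'')$ and $\omega_j\le\omega_{j-1}^4$. Let $I_j(t)=\{s\in[0,T]:|s-t|\le K_j^{-2}\}$.

A \emph{field} takes values in $\mathbb C^d$ and need not be divergence free. A \emph{stress} takes values in the complex symmetric traceless matrices, and $\phi\ot\psi$ is the symmetric traceless part of $\phi\otimes\psi$. For $0\le j\le n$ and $\gamma\in\{\alpha,\beta\}$, we measure a field $\phi$ and a stress $\tau$ at a point by
\begin{align*}
|\phi|_j(z)&=\sum_{l=0}^2K_j^{-1-l}\Big(|\nabla^l\phi(z)|+\sup_{s\in I_j(t)}\frac{|\nabla^l\phi(s,x)-\nabla^l\phi(t,x)|}{(K_j^2|s-t|)^\alpha}\Big),\\
|\tau|_j(z)&=\sup_{I\subset I_j(t)}(K_j^2|I|)^{-\gamma}\Big|\int_I\tau(s,x)\,\dif s\Big|,
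\end{align*}
where $I$ runs over intervals. Here $\tau$ may be the time derivative of a continuous function, in which case $\int_I\tau$ means the increment. At the top level we use continuous functions and put
\[
|\phi|_{n+1}(z)=K_{n+1}^{-1}\sup_{s\in I_{n+1}(t)}|\phi(s,x)|,\qquad|\tau|_{n+1}(z)=K_{n+1}^{-2}\sup_{s\in I_{n+1}(t)}|\tau(s,x)|.
\]
In all cases $|\phi|_j\le M^{-1}|\phi|_{j-1}$.

For any object $f$ with a pointwise size $|f|_j$, define
\begin{align*}
\|f\|_j&=\sup_z|f|_j(z),&\|f\|_{j,z}&=\sup_{z'}\omega_j(z,z')|f|_j(z'),\\
\|f\|_{j,*}^2&=K_j^{d+2}\int_{\mathbb D}\|f\|_{j,z}^2\,\dif z,&[f]_{j,\theta}(z)&=\sup_{z'}\omega_{j-1}(z,z')^\theta|f|_j(z').
\end{align*}
Let $X_j$ and $Y_j$ be the Banach spaces of fields and of stresses with norm $\|\cdot\|_j$. Let $\cF_j$ be the Banach space of holomorphic maps $F$ from the open unit ball of $X_j$ to $Y_j$ with $\|F\|_j<\infty$, where
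\[
|F|_j(z)=\sup_{\|\phi\|_j<1}\Big(|F[\phi]|_j(z)+\sup_{\|\psi\|_{j,z}\le1}|DF[\phi]\psi|_j(z)\Big).
\]
The weight on $\psi$ expresses that $F$ is almost local. Sizes of tuples are sums of the sizes of their entries. A superscript indicates $\gamma$ when needed. The $\alpha$-norms are at most twice the $\beta$-norms.

For $\theta\in[\frac14,4]$ and $p\ge1$ we have
\[
[f]_{j,\theta}(z)^p\le C^pK_j^{d+2}\int\omega_{j-1}(z,z')^{\theta p}\|f\|_{j,z'}^p\,\dif z'.
\]
It follows that
\begin{equation}\label{l2}
\|f\|_j\le C\|f\|_{j,*},\qquad K_{j-1}^{d+2}\int[f]_{j,1}^2\,\dif z\le C\|f\|^2_{j,*},
\end{equation}
and, for random $f$,
\begin{equation}\label{lp}
\big\|[f]_{j,\theta}(z)\big\|_{L^p(\Omega)}\le CM^{(d+2)/p}\sup_{z'}\big\|\|f\|_{j,z'}\big\|_{L^p(\Omega)}.
\end{equation}
Note also that a pointwise bound $|f'|_{j-1}\le[f]_{j,1}$ implies $\|f'\|_{j-1,z}\le[f]_{j,1}(z)$.

Smooth cutoff functions varying on scales larger than $K_j^{-1}$ act boundedly on $X_j$, on $Y_j$ (integrate by parts in time) and on $\cF_j$ (multiply the output).

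\begin{lemma}\label{bil}
Fix $z$ and $\theta\in\{1,4\}$. Suppose that a bilinear form on these spaces is bounded in modulus both by $[f]_{j,\theta}(z)\|f'\|_j$ and by $\|f\|_j[f']_{j,\theta}(z)$. Then it is bounded by $C[f]_{j,\theta/4}(z)[f']_{j,\theta/4}(z)$.
\end{lemma}
\begin{proof}
Take a smooth partition of unity $(\eta_y)$ at the parabolic scale $K_{j-1}^{-1}$, and put $\omega_y=\omega_{j-1}(z,y)$. The value of the form at $(\eta_yf,\eta_{y'}f')$ is at most
\[
C\min(\omega_y,\omega_{y'})^\theta(\omega_y\omega_{y'})^{-\theta/4}[f]_{j,\theta/4}[f']_{j,\theta/4}.
\]
The weight is at most $(\omega_y\omega_{y'})^{\theta/4}$, which is summable.
\end{proof}

\subsection{Frequency projections}
Let $\chi:[0,\infty)\to[0,1]$ be of Gevrey order $\frac32$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $P_j=\chi(|D|/K_j)$ and $\tilde P_j=\chi(|D|/4K_j)$ for $0\le j\le n$, and let $P_{n+1}$ be the identity. Define
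\[
\cI\tau(t)=\int_0^te^{(t-s)\Delta}\PP\dv\tau(s)\,\dif s,\qquad G_j=(P_j-P_{j-1})\cI.
\]
Since $P_0\cI=0$, we have $\sum_{j=1}^{n+1}G_j=\cI$.

\begin{lemma}\label{ker}
For $1\le j\le n+1$ and $\theta\in[0,4]$,
\[
[G_j\tau]_{j,\theta}\le C_M[\tau]_{j,\theta},\qquad|\tilde P_{j-1}\tau|_{j-1}\le CM^2[\tau]_{j,4},
\]
where $G_j\tau$ is measured as a field.
\end{lemma}
\begin{proof}
For $j\le n$, the symbol of $G_j$ is Gevrey and supported in an annulus. By Poisson summation its kernel is bounded by
\[
C_MK_j^{d+1}\exp\big(-c_M(K_j|x|)^{2/3}-c_MK_j^2t\big),
\]
and the same holds after applying $K_j^{-1}\nabla$ or $K_j^{-2}\partial_t$. This decays faster than any power of $\omega_{j-1}$. Integrating by parts in time on intervals of length $K_j^{-2}$ bounds $\nabla^lG_j\tau$. The time increments are bounded through
\[
\partial_tG_j\tau=\Delta G_j\tau+(P_j-P_{j-1})\PP\dv\tau,
\]
using $\gamma\ge\alpha$. For $j=n+1$, decompose into dyadic annuli. The annulus of radius $L\gtrsim K_n$ has operator norm $C/L$ on weighted $L^\infty$, which is summable.

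For the second bound, split an interval into $m\le3M^2$ equal pieces of length at most $K_j^{-2}$. This costs $M^{2\gamma}m^{1-\gamma}\le CM^2$. The kernel of $\tilde P_{j-1}$ is at most $CK_{j-1}^d\omega_{j-1}^5$.
\end{proof}

\subsection{Jets and symmetries}
For a matrix $S$ let $s_{S,x}(y)=S\sin(y-x)$, with the sine taken componentwise. This is a periodic substitute for the linear field with gradient $S$. The \emph{jets} $\sj F$ of $F\in\cF_j$ are the four stresses
\begin{equation}\label{jets}
F[0],\qquad DF[0]V,\qquad\tfrac12D^2F[0](V,V),\qquad(t,x)\mapsto(DF[0]s_{S,x})(t,x),
\end{equation}
where $V$ is a constant field. Let $|\sj F|_j(z)$ be the largest of their sizes for $|V|\le K_j$ and $|S|\le K_j^2$. Cauchy's estimates give $|\sj F|_j\le C|F|_j$. We write the last two jets as $\bc(V,V)$ and $-\ba S$, and put $\sm F=(\ba,\bc)$.

Call $F$ \emph{symmetric} if it commutes with spatial translations and with signed permutations of the coordinates. Its jets then do not depend on $x$. The first jet vanishes, because no nonzero traceless matrix is invariant. The second vanishes by the symmetry $x\mapsto-x$. So for symmetric $F$ the \emph{coupling} $\fm=\sm F$ depends on time only, and $\|\sj F\|_j=|\fm|_j$, where $|\fm|_j$ denotes the norm of the last two jets.

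We write $|\fm(t)|$ for the maximum of $|\ba S|$ and $|\bc(V,V)|$ over unit $S$ and $V$. Let $\sE_j$ denote averaging over the intervals of the time grid $K_j^{-2}\mathbb Z$. For $j\le i\le n$,
\begin{equation}\label{avg}
\|\sE_j\fm\|_\infty\le|\fm|_j\le2\|\fm\|_\infty,\qquad|\fm-\sE_i\fm|_j\le C(K_j/K_i)^{2-2\gamma}|\fm|_i.
\end{equation}
The last bound holds because only the two end pieces of an interval contribute to the integral of $\fm-\sE_i\fm$. In particular $|\fm|_j\le C|\fm|_i$.

A bounded coupling defines the local functional
\[
F^{\rm loc}_j(\fm)[\phi]=\tilde P_j\big(\bc(\phi,\phi)-\ba\nabla\phi\big).
\]
It satisfies $\sm F^{\rm loc}_j(\fm)=\fm$ and $\|F_j^{\rm loc}(\fm)\|_j\le C\|\fm\|_\infty$.

\subsection{Probabilistic elements}
Let $\xi=\partial_tB$. Its Cameron--Martin space $H$ consists of the real, mean-zero, divergence-free fields in $L^2(\mathbb D)$. Write $D_h$ for the derivative along $\xi+sh$. If a real function $f$ of the noise is $L$-Lipschitz along $H$, then
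\begin{equation}\label{gauss}
\bP(|f-\E f|>s)\le2e^{-s^2/2L^2},\qquad\|f-\E f\|_{L^p}\le C_p\big\||Df|_H\big\|_{L^p};
\end{equation}
see \cite{Pis86}. All random variables built in the iteration are continuous functions of the path of $B^N$ on open sets.

\section{Multiscale decomposition and estimates for the noise}\label{s3}

Let $r>0$ be a small constant, chosen in Section \ref{s6}, and set
\[
g=\lambda_N^2/r^2,\qquad v=\sqrt g\,u^N,\qquad\phi_0=\sqrt g\,e^{t\Delta}u_0.
\]
Let $\Pi_j$, $1\le j\le n$, be the orthogonal projection of $H$ onto the fields that have frequencies $|k|\le K_j$ and are constant on the intervals of the grid $K_j^{-2}\mathbb Z$. Put $\Pi_0=0$, and let $\Pi_{n+1}$ be the identity. In time this is the L\'evy--Ciesielski decomposition. The fields
\[
\zeta_j(t)=\sqrt g\int_0^te^{(t-s)\Delta}|D|^\fa\mathbf 1_{|D|\le N}(\Pi_j-\Pi_{j-1})\xi\,\dif s,\qquad1\le j\le n+1,
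\]
are independent, and \eqref{snsN} becomes
\begin{equation}\label{mild}
v=\phi_0+\sum_{j=1}^{n+1}\zeta_j-\cI(r\,v\ot v).
\end{equation}

\begin{lemma}\label{noise}
For $1\le j\le n+1$, $h\in H$ and $p<\infty$,
\[
\|D_h\zeta_j\|_{j,*}\le C_M\sqrt g\,\|h\|_H,\qquad\big\|\|\zeta_j\|_{j,z}\big\|_{L^p}\le C_{M,p}\sqrt g.
\]
For small $g$ we also have $\bP(\|\zeta_j\|_j>r)\le CTK_j^{d+2}e^{-c_Mr^2/g}$.
\end{lemma}
\begin{proof}
Put $f=g^{-1/2}D_h\zeta_j$ and $h_j=\mathbf 1_{|D|\le N}(\Pi_j-\Pi_{j-1})h$. We claim that
\[
\|f\|_{L^2}\le C_MK_j^{\fa-2}\|h\|_H.
\]
This is immediate for the modes $|k|>K_{j-1}$ and for $j=1$. On the remaining modes, the time primitive $\Theta$ of $h_j$ vanishes on the grid of level $j-1$, so $\|\Theta\|_{L^2}\le K_{j-1}^{-2}\|h\|_H$. There
\[
f=|D|^\fa\Big(\Theta+\Delta\int_0^te^{(t-s)\Delta}\Theta\,\dif s\Big),
\]
and the claim follows because $\fa\ge0$.

Now $f$ has frequencies at most $K_j$, and $\partial_tf=\Delta f+|D|^\fa h_j$. For $j\le n$, the function $h_j$ is constant on grid intervals. Local suprema are therefore controlled by weighted local $L^2$ norms, and
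\[
\|f\|_{j,*}\le CK_j^{d/2}\big(\|f\|_{L^2}+K_j^{\fa-2}\|h\|_H\big)\le C_M\|h\|_H.
\]
This is where $d+2\fa=4$ enters. The bound holds even with H\"older exponent $1$ in time if $j\le n$, and with exponent $\frac12$ if $j=n+1$. The standard deviation of a linear functional of $\xi$ is its norm on $H$. So Kolmogorov's criterion gives the moment bound. The tail bound follows from \eqref{gauss} and a union bound over space-time cells.
\end{proof}

Write $\zeta_{>j}=\sum_{i>j}\zeta_i$. The same argument shows that
\begin{equation}\label{rough}
\E|(\zeta_{>j})_k(t)|^2\le Cg|k|^{2\fa}K_j^{-2}\quad(|k|\le K_j),\qquad\Big\|\sup_{\mathbb D}|P_{j-1}\zeta_{>j}|\Big\|_{L^p}\le C_{M,p,T}\sqrt g\,K_j^{1+6/p}.
\end{equation}

One step of the iteration is defined as follows. Given $a=(F,\zeta)\in\cF_j\times X_j$ and a field $\phi$, we solve for $w=w_j(a,\phi)$ and set
\begin{equation}\label{step}
w=\zeta-G_jF[\phi+w],\qquad\cR_j(a)[\phi]=\tilde P_{j-1}F[\phi+w].
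\end{equation}
We first go down the scales and then come back up:
\begin{equation}\label{downup}
F_{n+1}[\phi]=r\,\phi\ot\phi,\qquad F_{j-1}=\cR_j(F_j,\zeta_j),\qquad\phi_j=\phi_{j-1}+w_j(F_j,\zeta_j,\phi_{j-1}).
\end{equation}
If all these objects are defined, then $F_j[\phi_j]=\tilde P_jF_{n+1}[\phi_{n+1}]$ for $j\le n$. Since $G_j\tilde P_j=G_j$, the field $v=\phi_{n+1}$ is a continuous solution of \eqref{mild}. By the standard uniqueness and smoothing of bounded mild solutions, $g^{-1/2}v$ is then $u^N$.

\section{The iterative construction}\label{s4}

We also need the iteration with the slow noise switched off. Fix $0\le j_*\le n$, replace $\zeta_j$ by zero for $j\le j_*$, and put
\[
\varrho_j=g^2+\sqrt g\,2^{-(j_*-j)_+}.
\]
The actual equation corresponds to $j_*=0$.

\begin{proposition}\label{prop1}
There are $M,\Lambda,r,\hat\lambda_0,c$, depending only on $d$, such that the following holds for $\hat\lambda<\hat\lambda_0$, all large $N$ and every $j_*$.

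On an event $\Omega_N$ of probability at least $1-e^{-c/g}$, all $F_j$ are defined, with $\|F_j\|_j^\beta\le\Lambda r$ and $\|\zeta_j\|_j\le r$ for $j\ge1$. There are random functionals $\hat F_j$ that depend only on $(\zeta_i)_{i>j}$, equal $F_j$ on $\Omega_N$, and satisfy $\|\hat F_j\|^\beta_j\le\Lambda r$ everywhere. The means $\bar F_j=\E\hat F_j$ are symmetric, and $\fM_j=\sm\bar F_j$ satisfies $|\fM_j|^\beta_j\le3r$. Moreover, for $p<\infty$,
\begin{align}
\big\|\|\hat F_j-\bar F_j\|^\alpha_{j,z}\big\|_{L^p}&\le C_p\varrho_j,&&1\le j\le n+1,\label{fluct}\\
\|\bar F_{j-1}-\cR_j(\bar F_j,0)\|^\alpha_{j-1}+|\fM_{j-1}-\fM_j|^\alpha_{j-1}&\le C\varrho_j^2,&&2\le j\le n+1.\label{drift}
\end{align}
\end{proposition}

After decreasing $c$, we may use the same event $\Omega_N$ for all $j_*$.

Let $\fm^\nu$ be the coupling of the Navier--Stokes equations with viscosity $\nu$. Thus $\bc(V,V)=rV\ot V$, and $\ba S$ is the traceless part of $(\nu-1)(S+S^{\mathsf T})$. Put
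\[
\nu_j=\big(1+\fb_d\lambda_N^2\log(K_n/K_j)\big)^{1/3}.
\]

\begin{proposition}\label{prop2}
Let $j_*=0$ and $\fm_j=\sE_j\fM_j$. If $\hat\lambda_0$ is small enough, then
\[
\lim_{N\to\infty}\ \max_{1\le j\le n}\ \sup_{t\ge1/K_j}|\fm_j(t)-\fm^{\nu_j}|=0.
\]
\end{proposition}

\section{Estimate of one step}\label{s5}

This section is deterministic, and $\gamma$ is either $\alpha$ or $\beta$. For $F\in\cF_j$ put $(\iota F)[\phi]=\tilde P_{j-1}F[\phi]$. By Lemma \ref{ker}, $|\iota F|_{j-1}\le CM^2[F]_{j,1}$.

\begin{lemma}\label{nonlin}
There is $\epsilon_M>0$ such that the following holds for $1\le j\le n+1$. If $\|a\|_j<\epsilon_M$ and $\|\phi\|_j<\frac14$, then \eqref{step} has a unique solution with $\|w\|_j<\frac14$. It is holomorphic in $(a,\phi)$, and
\[
[Dw_j(\dot a,\dot\phi)]_{j,1}\le C_M([\dot a]_{j,1}+[\dot\phi]_{j,1}).
\]
The map $\cR_j$ is holomorphic with values in $\cF_{j-1}$, and $\cR_j(0)=0$. For $\dot a=(\dot F,\dot\zeta)$,
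\begin{align}
|D\cR_j(a)\dot a-\iota\dot F|_{j-1}&\le C_M\|a\|_j[\dot a]_{j,1},\label{first}\\
|D^2\cR_j(a)(\dot a,\dot a)|_{j-1}&\le C_M[\dot a]_{j,1/4}^2.\label{second}
\end{align}
If $F$ is symmetric and $j\ge2$, then $\cR_j(F,0)$ is symmetric and $\sm\cR_j(F,0)=\sm\iota F=\sm F$.
\end{lemma}
\begin{proof}
We work on a ball of radius $8\epsilon_M$, which leaves room for Cauchy's estimates. Since $\omega_j\le\omega_{j-1}^4$, we have
\[
[DF[\phi]\psi]_{j,\theta}\le\|F\|_j[\psi]_{j,\theta}\qquad\text{for }\theta\in[0,4].
\]
Lemma \ref{ker} with $\theta=0$ shows that \eqref{step} is a contraction for small $\epsilon_M$. This gives $w$ and its holomorphy.

Let $\tau(a,\phi)=F[\phi+w]$. Its derivative satisfies
\[
\dot\tau=\dot F[\phi+w]+DF[\phi+w](\dot\phi+\dot w),\qquad\dot w=\dot\zeta-G_j\dot\tau.
\]
Absorbing the term containing $G_j\dot\tau$, we get
\begin{equation}\label{taudot}
[\dot\tau]_{j,\theta}\le2\big([\dot a]_{j,\theta}+[\dot\phi]_{j,\theta}\big),\qquad\theta\in[0,4].
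\end{equation}
The bound on $Dw_j$ follows. The unit ball of $X_{j-1}$ lies in $\{\|\phi\|_j<\frac1{16}\}$. So Lemma \ref{ker} and \eqref{taudot} show that $\cR_j$ is bounded in $\cF_{j-1}$. Each of its evaluations is holomorphic, hence so is $\cR_j$.

Apply Cauchy's estimate to \eqref{taudot} with $\theta=4$, once in $\phi$ and once in $a$. The quantity $[D_aD_\phi\tau(\dot a,\psi)]_{j,4}$ is then at most $C_M[\dot a]_{j,4}\|\psi\|_j$, and also at most $C_M\|\dot a\|_j[\psi]_{j,4}$. By Lemma \ref{bil} it is at most $C_M[\dot a]_{j,1}[\psi]_{j,1}$. Since $[\psi]_{j,1}(z)\le\|\psi\|_{j-1,z}$, we conclude that
\[
|D\cR_j(a)\dot a|_{j-1}\le C_M[\dot a]_{j,1}.
\]
Now $D\cR_j(0)\dot a=\iota\dot F$, so another Cauchy estimate gives \eqref{first}. It also gives $|D^2\cR_j(a)(\dot a,\dot b)|_{j-1}\le C_M[\dot a]_{j,1}\|\dot b\|_j$. The second derivative is symmetric, so Lemma \ref{bil} yields \eqref{second}.

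Finally, $\cR_j$ commutes with the symmetries. A symmetric $F$ maps constant fields to spatially constant stresses, and $DF[0]$ preserves spatial frequencies. For $j\ge2$, the operator $G_j$ annihilates the frequencies $|k|\le1$. Hence $w=0$ for constant $\phi$, and $D_\phi w\,s_{S,x}=0$ at $\phi=0$. This proves the last assertion.
\end{proof}

\begin{lemma}\label{lin}
For $1\le j\le n$ and $F\in\cF_j$,
\begin{align}
\|\iota F\|_{j-1,*}&\le CM^{-1/6}\|F\|_{j,*},\label{contr2}\\
|\iota F|_{j-1}&\le CM^{-1/5}[F]_{j,1}+CM^2[\sj F]_{j,1}.\label{contrinf}
\end{align}
\end{lemma}
\begin{proof}
Fix $z=(t,x)$, $\|\phi\|_{j-1}<1$ and $\|\psi\|_{j-1,z}\le1$. Let $\tau$ be $F[\phi]$ or $DF[\phi]\psi$. Note that $\|\psi\|_{j-1,z'}\le\omega_{j-1}(z,z')^{-1}$ for every $z'$.

\emph{Proof of \eqref{contr2}.} We have $|\tau|_j(z')\le\omega_{j-1}(z,z')^{-1}|F|_j(z')$. Split $I\subset I_{j-1}(t)$ into $m=\lceil K_j^2|I|\rceil$ equal intervals with midpoints $t_l$. Since $\gamma\ge\frac12$,
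\[
\Big|\int_I\tau(s,x')\dif s\Big|\le\Big(\frac{K_j^2|I|}m\Big)^\gamma\sum_l|\tau|_j(t_l,x')\le(K_j^2|I|)^\gamma\Big(\sum_l|\tau|_j(t_l,x')^2\Big)^{1/2}.
\]
Integrate against the kernel of $\tilde P_{j-1}$ and apply the Cauchy--Schwarz inequality in $x'$. This gives
\[
|\iota F|_{j-1}(z)^2\le CM^{4\gamma}K_{j-1}^dK_j^2\int\omega_{j-1}(z,z')^2\|F\|_{j,z'}^2\,\dif z'.
\]
The same bound holds for $\|\iota F\|_{j-1,z}^2$. Integrating in $z$, we obtain \eqref{contr2} with the factor $M^{2\gamma-d/2}\le M^{-1/6}$.

\emph{Proof of \eqref{contrinf}.} Fix $z'=(t',x')$. For a field $f$, put $V_f=f(z')$ and $S_f=\nabla f(z')$. Taylor's formula gives
\begin{equation}\label{taylor}
\|f\|_{j,z'}+M\|f-V_f\|_{j,z'}+M^{2\alpha}\|f-V_f-s_{S_f,x'}\|_{j,z'}\le CM^{-1}\|f\|_{j-1,z'}.
\end{equation}
Indeed, at level $j$ a term with $l$ space derivatives gains $M^{-1-l}$, and a time increment gains a further $M^{-2\alpha}$. Replacing the linear function by the sine costs $M^{-2}K_j^{-1}\le M^{-3}$. The growth of the remainders is absorbed because $(1+K_j|z'-z''|)^3\omega_j\le C\omega_{j-1}$.

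By Cauchy's estimates at the point $z'$, for $l\le2$ and $\|\phi'\|_j\le\frac12$,
\[
|D^{l+1}F[\phi'](f,f_1,\dots,f_l)|_j(z')\le C|F|_j(z')\|f\|_{j,z'}\prod_i\|f_i\|_j.
\]
Since $\|\phi\|_j\le M^{-1}$, we may replace
\[
F[\phi]\ \text{ by }\ F[0]+DF[0]\phi+\tfrac12D^2F[0](\phi,\phi),\qquad DF[\phi]\psi\ \text{ by }\ DF[0]\psi+D^2F[0](\phi,\psi).
\]
The errors have size $CM^{-3}|F|_j(z')\omega_{j-1}(z,z')^{-1}$. Next use \eqref{taylor}. In the linear terms, replace each argument $f$ by $V_f+s_{S_f,x'}$. In the quadratic terms, replace the arguments by $V_f$, one at a time. Only jets remain, so
\[
|\tau|_j(z')\le C\omega_{j-1}(z,z')^{-1}\big(|\sj F|_j(z')+M^{-1-2\alpha}|F|_j(z')\big).
\]
Lemma \ref{ker} multiplies this by $CM^2$, and $1-2\alpha=-\frac15$.
\end{proof}

\section{Detailed iteration: proof of Proposition \ref{prop1}}\label{s6}

\subsection{Choice of parameters}
Let $C\ge1$ dominate the constants in \eqref{lp}, in Lemma \ref{lin} and in the bound on $\iota$ preceding Lemma \ref{nonlin}. Choose $M$ with $C^2M^{-1/10}\le\frac18$. Then choose $\Lambda\ge8CM^2+3$ so large that $\|F^{\rm loc}_j(\fm)\|_j\le\Lambda r$ whenever $\|\fm\|_\infty\le3r$. Next choose $r$ small in terms of $M$ and $\Lambda$. In particular we require $(\Lambda+3)r\le\epsilon_M/2$.

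Let $a=(F,\zeta)$ and $a'=(F',\zeta')$ have norm at most $2(\Lambda+3)r$. For $j\le n$, Lemmas \ref{nonlin} and \ref{lin} and \eqref{l2} give
\begin{align}
\|\cR_j(a)\|_{j-1}&\le\tfrac18\|F\|_j+CM^2\|\sj F\|_j+r,\label{A}\\
\|D\cR_j(a)\dot a\|_{j-1,*}&\le\tfrac14\|\dot F\|_{j,*}+C_M\|\dot\zeta\|_{j,*},\label{B}\\
\|\cR_j(a)-\cR_j(a')\|_{j-1,z}&\le\big(2CM^{-1/5}[F-F']_{j,1}+C_M[\sj(F-F')]_{j,1}+C_M[\zeta-\zeta']_{j,1}\big)(z).\label{C}
\end{align}
At $j=n+1$ we only need \eqref{B} with $\dot F=0$ and \eqref{C} with $F=F'$. Both follow from Lemma \ref{nonlin}. In place of \eqref{A} we use $\|F_n\|_n\le3CM^2r+r\le\Lambda r$.

From now on, constants $C,c$ may depend on $M,\Lambda,r$, whereas $C_M$ remains independent of $r$. Finally we choose $\hat\lambda_0$ so that $gn\le C\hat\lambda^2$ is as small as required. We always take $N$ large in terms of $T$, $u_0$ and $\hat\lambda$.

\subsection{Construction of $\hat F_{j-1}$}
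We define random variables $\cN_j\in[0,3]$ by downward induction, starting from $\cN_{n+1}=0$. The functional $F_j$ will be defined on $\{\cN_j<3\}$, and we set
\[
\hat F_j=\chi(\cN_j/2)F_j,\qquad\bar F_j=\E\hat F_j.
\]
The induction hypothesis is that, for all $i\ge j$,
\begin{equation}\label{hyp}
\|F_i\|^\beta_i\le\Lambda r\ \text{ on }\{\cN_i<3\},\qquad|\fM_i|^\beta_i\le3r.
\end{equation}
It holds for $j=n+1$, where $\fM_{n+1}=\fm^1$. Let $\cN_{j-1}=3$ where $\cN_j=3$, and elsewhere put
\[
\cN_{j-1}=3\wedge\max\Big(\cN_j,\ r^{-1}\|\zeta_j\|_j,\ r^{-1}\|\sj(F_j-\bar F_j)\|^\beta_j\Big).
\]
The law of the noise and all the norms are invariant under the symmetries. By induction, $\cN_{j-1}$ is invariant and $\bar F_{j-1}$ is symmetric.

On $\{\cN_{j-1}<3\}$ we have $\|\zeta_j\|_j\le3r$ and $\|\sj F_j\|_j^\beta\le6r$. So $F_{j-1}$ is defined there, and \eqref{A} gives $\|F_{j-1}\|^\beta_{j-1}\le\Lambda r$. It remains to prove the second half of \eqref{hyp} at level $j-1$. The estimates leading to it use \eqref{hyp} only for $i\ge j$, and their constants are uniform in $j$.

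\subsection{Dependence on the noise}
Iterate \eqref{B} and use Lemma \ref{noise}. On $\{\cN_j<3\}$ this gives
\begin{equation}\label{mall}
\|D_hF_j\|^\beta_j\le C\|D_hF_j\|^\beta_{j,*}\le C\varrho_j\|h\|_H.
\end{equation}
Each quantity in the maximum defining $\cN_{j-1}$ is therefore locally $C\sqrt g$-Lipschitz along $H$, on the open set where it is defined. Also $\cN_{j-1}$ is continuous, because $\cN_j\le\cN_{j-1}\le3$. Taking maxima does not increase Lipschitz constants. Hence $\cN_j$ and $\cN_{j-1}$ are globally $C\sqrt g$-Lipschitz along $H$, and
\begin{equation}\label{mallhat}
\|D_h\hat F_j\|^\beta_j\le C\big(\varrho_j+\sqrt g\,\mathbf 1_{\cN_j>1}\big)\|h\|_H.
\end{equation}

\subsection{Probability of the good event}
The norm $\|\sj(\hat F_j-\bar F_j)\|^\beta_j$ is a supremum of centered scalar variables, indexed by $(I,x,V,S)$ and a matrix entry. By \eqref{mallhat} and \eqref{gauss}, each has tails $Ce^{-cs^2/g}$.

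A polynomial number of them suffices. Indeed, $F_j[\phi]$ is $\tilde P_j$ applied to $F_{n+1}$ at a field in the unit ball of $X_{n+1}$. By Cauchy's and Bernstein's inequalities, the jets and their spatial gradients are bounded pointwise by $CK_{n+1}^C$. Since $\beta<1$, intervals shorter than $cK_n^{-C}$ contribute at most $r/2$. On the other intervals, the supremum is within $r/2$ of a maximum over $C(TK_n)^C$ indices.

With Lemma \ref{noise} we obtain
\[
\bP(\cN_{j-1}>1)\le\bP(\cN_j>1)+C(TK_n)^Ce^{-c/g}.
\]
Now $e^{-c/g}=N^{-cr^2/\hat\lambda^2}$. So for small $\hat\lambda_0$, summing over levels gives
\begin{equation}\label{prob}
\bP(\cN_{j-1}>1)\le e^{-c/g}
\end{equation}
with a smaller $c$. At the end of the induction we take $\Omega_N=\{\cN_0\le1\}$.

\subsection{Verification of \eqref{fluct}}
We may assume $p\ge100$. Combining \eqref{mallhat}, \eqref{prob} and the second inequality in \eqref{gauss}, we get
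\[
\Big\|\int_I\sj(\hat F_j-\bar F_j)(s,x)\,\dif s\Big\|_{L^p}\le C_p\varrho_j(K_j^2|I|)^\beta,\qquad|I|\le2K_j^{-2}.
\]
The jets have spatial frequencies at most $5K_j$, and $\beta-\frac1p>\alpha$. Bernstein's inequality and Kolmogorov's criterion give
\[
\big\|\|\sj(\hat F_j-\bar F_j)\|^\alpha_{j,z}\big\|_{L^p}\le C_p\varrho_j.
\]
This is the reason for using two exponents.

Take an independent copy of the noise, denoted by a prime, and put
\[
b_j=\sup_z\big\|\|\hat F_j-\hat F'_j\|^\alpha_{j,z}\big\|_{L^p}.
\]
Where both copies satisfy $\cN_{j-1}\le1$, we apply \eqref{C} and \eqref{lp}, noting that $2C^2M^{-1/5+6/p}\le\frac14$. Elsewhere we use \eqref{prob}. The result is
\[
b_{j-1}\le\tfrac14b_j+C_p\varrho_j.
\]
Since $b_{n+1}=0$ and $\varrho_j\le2\varrho_{j-1}$, we get $b_j\le C_p\varrho_j$. Jensen's inequality gives \eqref{fluct}.

\subsection{Verification of \eqref{drift} and \eqref{hyp}}
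Let $j\ge2$ and $\hat\zeta_j=\zeta_j\mathbf 1_{\|\zeta_j\|_j\le r}$. By \eqref{prob},
\[
\bar F_{j-1}=\E\cR_j(\hat F_j,\hat\zeta_j)+O(e^{-c/g}).
\]
Expand $\cR_j$ at $(\bar F_j,0)$. The linear term has mean zero. By \eqref{second}, \eqref{lp}, \eqref{fluct} and Lemma \ref{noise}, the expected remainder has $\alpha$-norm at most $C\varrho_j^2$. Since $\sm\cR_j(\bar F_j,0)=\fM_j$, this proves \eqref{drift}.

In the $\beta$-norm, \eqref{first} and $\sm\iota\bar F_j=\fM_j$ give the cruder bound $|\fM_{j-1}-\fM_j|^\beta_{j-1}\le C_M\Lambda^2r^2$. Now write $\fM_{j-1}$ as $\fm^1$ plus the increments $\fM_i-\fM_{i+1}$. Bound the average $\sE_i$ of each increment by \eqref{drift}, and the rest by \eqref{avg} and the cruder bound. This gives
\[
|\fM_{j-1}|^\beta_{j-1}\le2r+\sum_{i=j-1}^n\Big(Cg+C_M\Lambda^2r^2M^{-\frac23(i-j+1)}\Big)\le3r,
\]
by the choice of $r$ and then of $\hat\lambda_0$. The induction is complete.\qed

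\section{The running viscosity: proof of Proposition \ref{prop2}}\label{s7}

From here on we use $\gamma=\alpha$, and $h$ denotes the integer $\lceil\log_2(1/g)\rceil=O(\log\log N)$.

\subsection{Reference functionals}
Fix $1\le j\le n-h$. Note that $\|\fm_{j+h}\|_\infty\le3r$. Define deterministic symmetric functionals by
\[
F^\circ_{j+h}=F^{\rm loc}_{j+h}(\fm_{j+h}),\qquad F^\circ_{i-1}=\cR_i(F^\circ_i,0).
\]
By Lemma \ref{nonlin} and \eqref{A}, we have $\sm F_i^\circ=\fm_{j+h}$ and $\|F_i^\circ\|_i\le\Lambda r$ for $1\le i\le j+h$. We claim that
\begin{equation}\label{ref}
\big\|\|\hat F_j-F^\circ_j\|_{j,z}\big\|_{L^p}\le C_p\sqrt g.
\end{equation}
Indeed, for $j\le i\le j+h$, \eqref{drift} and \eqref{avg} give $|\fM_i-\fm_{j+h}|_i\le Chg+C4^{i-j-h}$. Then \eqref{C} and \eqref{drift} yield
\[
\|\bar F_{i-1}-F^\circ_{i-1}\|_{i-1}\le\tfrac14\|\bar F_i-F_i^\circ\|_i+Chg+C4^{i-j-h}.
\]
Hence $\|\bar F_j-F_j^\circ\|_j\le Ch(g+4^{-h})\le C\sqrt g$. Together with \eqref{fluct}, this proves \eqref{ref}.

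\subsection{Localization}\label{sloc}
Fix $J\ge1$ and let $j'=j-J\ge0$. An \emph{input} is a triple
\[
\bb=(F,\zeta,\phi),\qquad F\in\cF_j,\quad\zeta=(\zeta_i)_{j'<i\le j},\quad\phi\in X_{j'}.
\]
Running \eqref{downup} between the levels $j$ and $j'$ produces a functional $\cR^J(F,\zeta)\in\cF_{j'}$ and a field $\mathcal S(\bb)\in X_j$. Call $\bb$ \emph{admissible} if $\|\phi\|_{j'}<1$ and every step stays in the ball of radius $\epsilon_M$. Lemma \ref{nonlin} has two consequences.

First, all inputs within a distance $c_J$ of $\bb^\circ=(F_j^\circ,0,0)$ are admissible, and $\cR^J$ and $\mathcal S$ are bounded and holomorphic there.

Second, compare two admissible inputs one step at a time. Their outputs at $z$ differ by at most $C_J$ times the supremum of the difference of the inputs, weighted by $\omega_{j'}(z,\cdot)$.

The actual input need not be within $c_J$ of $\bb^\circ$ globally, but it is so near a given point. Suppose that $\bb-\bb^\circ$ is bounded by $C_p\sqrt g$ in the local $L^p$ norms of \eqref{ref}. Fix $z$, and let $\eta$ be a smooth cutoff equal to $1$ within distance $K_{j'}^{-1}\log^4(1/g)$ of $z$ and supported within twice that distance. Put
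\[
\bb^\eta=(F^\eta,\zeta^\eta,\phi^\eta)=\bb^\circ+\eta(\bb-\bb^\circ),\qquad\mathcal D=\|\bb^\eta-\bb^\circ\|.
\]
The support of $\eta$ meets only polylogarithmically many cells in $1/g$. Therefore
\begin{equation}\label{loc}
\|\mathcal D\|_{L^p}\le C_{J,p}\,g^{0.49},\qquad\bP(\mathcal D\ge c_J/2)\le C_Jg^{10}.
\end{equation}
If $\bb$ is admissible and $\mathcal D<c_J$, then the outputs of $\bb$ and $\bb^\eta$ at $z$ differ by at most $C_Jg^2$. By Cauchy's estimates, the cutoff can be removed from first and second derivatives at $\bb^\circ$ with an error $C_Jg^2$ times the corresponding power of $\|\bb-\bb^\circ\|$.

\subsection{Increment over a block}
Let $j'\ge1$. Define the second-order term
\begin{equation}\label{Q}
Q(\fm_{j+h})=\frac1{2g}\,\E\,\sm\,D_\zeta^2\cR^J(F_j^\circ,0)(\zeta,\zeta).
\end{equation}
In this formula $\fm_{j+h}$ enters only through $F_j^\circ$, so it defines $Q(\fm)$ for any symmetric coupling with $\|\fm\|_\infty\le3r$. We claim that, uniformly in time,
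\begin{equation}\label{block}
\fm_{j'}=\sE_{j'}\big(\fm_j+gQ(\fm_{j+h})\big)+O\big(g+C_Jg^{5/4}\big),
\end{equation}
where the implicit constant does not depend on $J$.

Let $\fM'_{j'}$ be the mean coupling of the iteration with $j_*=j$. The two iterations agree down to level $j$. Summing \eqref{drift} for the second one gives
\[
|\fM'_{j'}-\fM_j|_{j'}\le C\sum_{j'<i\le j}\big(g^4+g4^{i-j}\big)\le Cg.
\]

Next fix a grid interval $I$ of level $j'$ and a point $z=(t,x)$ with $t\in I$. Let $\ell(F)$ be the average of $\sm F(\cdot,x)$ over $I$, so that $|\ell(F)|\le C|F|_{j'}(z)$. Localize the input $(\hat F_j,\zeta,0)$, which is permitted by \eqref{ref} and Lemma \ref{noise}. With $A=\{\mathcal D<c_J/2\}$, we get on $I$
\[
\sE_{j'}(\fM_{j'}-\fM'_{j'})=\E\Big[\mathbf 1_A\,\ell\big(\cR^J(F^\eta,\zeta^\eta)-\cR^J(F^\eta,0)\big)\Big]+O(C_Jg^2).
\]
On $A$, the difference inside $\ell$ equals
\[
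D_\zeta\cR^J(F^\eta,0)\zeta^\eta+\tfrac12D^2_\zeta\cR^J(F_j^\circ,0)(\zeta^\eta,\zeta^\eta)+O(C_J\mathcal D^3).
\]
The first term does not contribute, because $\zeta$ is independent of $\hat F_j$ and $A$ is invariant under $\zeta\mapsto-\zeta$. In the second term we remove $\eta$ and $\mathbf 1_A$ as above. The last term is $O(C_Jg^{5/4})$ in expectation by \eqref{loc}. This proves \eqref{block}.

\subsection{Conclusion}
Put
\[
\delta_j=\sup_{t\ge1/K_j}|\fm_j(t)-\fm^{\nu_j}|,\qquad\delta=\max_{1\le j\le n}\delta_j.
\]
For $j>n-h-J$, \eqref{drift} gives $\delta_j\le C(h+J)g$.

Now consider a block as above and $t\ge1/K_{j'}$. By \eqref{QLip} in Appendix \ref{sA},
\[
|Q(\fm_{j+h})-Q(\fm^{\nu_j})|(t)\le CJ\big(\delta+hg+e^{-cK_{j'}}\big).
\]
By \eqref{Qiso} and $r^2g=\lambda_N^2$,
\[
\fm^{\nu_j}+gQ(\fm^{\nu_j})(t)=\fm^{\nu_{j'}}+O(g+J^2g^2).
\]
Since $1/K_{j'}$ is a grid point of level $j'$, \eqref{block} yields
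\[
\delta_{j'}\le\delta_j+CJg\big(\delta+e^{-cK_{j'}}\big)+Cg+C_Jg^{5/4}.
\]
Summing over at most $n/J$ blocks gives
\[
\delta\le Cgn\,\delta+C/J+o(1)\qquad\text{as }N\to\infty.
\]
For small $\hat\lambda_0$ we have $Cgn\le\frac12$. Letting $N\to\infty$ and then $J\to\infty$ proves the proposition.\qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s8}

For large $N$ we have $\|\phi_0\|_0<1$. On $\Omega_N$, Lemma \ref{nonlin} then defines $\phi_1,\dots,\phi_{n+1}$ with $\|\phi_j\|_j<\frac12$. As explained in Section \ref{s3}, this proves Theorem \ref{thm1}(1). In the rest of this section, $L^p$ norms are taken over $\Omega_N$.

\subsection{Uniform bounds}
From \eqref{step},
\[
[\phi_j]_{j,1}(z)\le M^{-1}\|\phi_{j-1}\|_{j-1,z}+\big([\zeta_j]_{j,1}+C_M[F_j[0]]_{j,1}+C_M\Lambda r[\phi_j]_{j,1}\big)(z).
\]
The last term can be absorbed. Since $\bar F_j[0]=0$, we can apply \eqref{fluct} to $F_j[0]$. Iterating, and recalling that $\varrho_j$ is nondecreasing, we obtain
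\begin{equation}\label{phib}
\big\|\|\phi_j\|_{j,z}\big\|_{L^p}\le C_p(\varrho_j+\|\phi_0\|_0).
\end{equation}
This holds for every $j_*$. It also holds, without the term $\|\phi_0\|_0$, if the upward recursion is started from zero at any level.

Take $j_*=0$. Constants may now depend on $T$ and $u_0$. We have $P_{j-1}v=P_{j-1}(\phi_j+\zeta_{>j})$ and $v=\phi_{n+1}$. So \eqref{phib} and \eqref{rough} give
\[
\Big\|\sup_{\mathbb D}|P_{j-1}u^N|\Big\|_{L^p}\le C_pK_j^{1+6/p},\qquad\Big\|\sup_{\mathbb D}|u^N|\Big\|_{L^p}\le C_pK_n^{1+6/p}.
\]
Hence $u^N$ is bounded in probability in $C([0,T];C^{-1-\kappa})$ for every $\kappa>0$.

\subsection{Linearization in a window}
Fix $J$, and let $j\le n-h$ and $j'=j-J\ge0$. We have $\phi_j=\mathcal S(F_j,\zeta,\phi_{j'})$. Put $\phi_j'=\mathcal S(F_j,0,0)$. This is the level-$j$ field of the iteration with $j_*=j$, started from zero at level $j'$. By \eqref{phib}, its intermediate fields satisfy
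\begin{equation}\label{primed}
\big\|\|\phi'_i\|_{i,z}\big\|_{L^p}\le C_p\big(g^2+\sqrt g\,2^{i-j}\big),\qquad j'\le i\le j.
\end{equation}
Moreover $\phi'_j$ and $\phi_i'$ have the same modes for $|k|\le K_i/2$.

By \eqref{ref}, \eqref{phib} and Lemma \ref{noise}, Section \ref{sloc} applies to the input $(F_j,\zeta,\phi_{j'})$. Expanding $\mathcal S$ at $\bb^\circ$, with remainder $O(C_J\mathcal D^2)$, gives
\begin{equation}\label{window}
\sup_z\big\|\|\phi_j-\phi'_j-y\|_{j,z}\big\|_{L^2}\le C_Jg^{9/10},\qquad y=D\mathcal S(\bb^\circ)(0,\zeta,\phi_{j'}).
\end{equation}

The field $y$ is explicit. Write $\fm_{j+h}=(\ba,\bc)$ and
\begin{equation}\label{ak}
\ba_t(k)V=\PP_k\,\ba_t(V\otimes k)\,k.
\end{equation}
Let $0<|k|\le K_j/2$, and suppose that $j'=0$ or $|k|>K_{j'}$. Linearizing the steps between the levels $j'$ and $j+h$ shows that $Y_k=g^{-1/2}y_k$ solves
\begin{equation}\label{Y}
\partial_tY_k=-\big(|k|^2+\ba_t(k)\big)Y_k+|k|^\fa(\Pi_j\xi)_k,\qquad Y_k(0)=(u_0)_k.
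\end{equation}
For these $k$ we also have $v_k=(\phi_j)_k+(\zeta_{>j})_k$. For the coupling $\fm^\nu$, the operator \eqref{ak} equals $(\nu-1)|k|^2$ on $k^\perp$.

\subsection{Proof of Theorem \ref{thm1}(2)}
By the uniform bounds, it suffices to show that $u^N_k\to Z_k^{\nu(0)}$ in probability in $C([0,T])$ for each $k$. Take $j=J$ fixed and large, so that $j'=0$. For fixed $j$, the local norms are equivalent to supremum norms. By \eqref{window} and \eqref{primed},
\[
u_k^N=Y_k+g^{-1/2}(\zeta_{>j})_k+R,\qquad\limsup_{N\to\infty}\Big\|\sup_t|R|\Big\|_{L^2}\le C_k2^{-j}.
\]
Here $j+h\to\infty$ and $j+h=o(n)$. So Proposition \ref{prop2} shows that $\ba_t(k)\to(\nu(0)-1)|k|^2$ on $k^\perp$, boundedly and for each $t>0$. Hence $Y_k$ converges uniformly to the solution of \eqref{Y} with viscosity $\nu(0)$.

Now let $j\to\infty$. The primitive of $(\Pi_j\xi)_k$ is the piecewise linear interpolation of $B_k$, which converges uniformly to $B_k$. So this solution tends to $Z_k^{\nu(0)}$. For the same reason $g^{-1/2}(\zeta_{>j})_k$ tends to zero, uniformly in $N$.\qed

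\subsection{Proof of Theorem \ref{thm2}}
Let $J$ be large and even, and choose $j$ with $K_{j-J/2}\le L<K_{j-J/2+1}$. Then $\varphi(\cdot/L)$ is supported in $\{K_{j'}<|k|\le K_j/2\}$. Apply $L^{-1}\varphi(D/L)$ to
\[
u^N=g^{-1/2}\big(y+\phi_j'+\zeta_{>j}+(\phi_j-\phi'_j-y)\big),
\]
which is valid on these modes. Evaluate at $(t,x)$ and take $L^2$ norms. The last term tends to zero by \eqref{window}. The term $\phi_j'$ contributes $O(2^{-J/2})+o(1)$ by \eqref{primed}. The term $\zeta_{>j}$ contributes $O(L/K_j)$ by \eqref{rough}.

By Proposition \ref{prop2}, $\fm_{j+h}\to\fm^{\nu(\theta)}$ uniformly on $[t/2,t]$. The contribution of $u_0$ is negligible, since $u_0$ is smooth. For the centered parts, \eqref{Y} and the It\^o isometry give
\[
\operatorname{Var}\big(Y_k(t)-Z_k^{\nu(\theta)}(t)\big)\le C|k|^{2\fa-2}\big(|k|^2K_j^{-2}+o(1)\big).
\]
Distinct modes are uncorrelated, so this contributes $O(L/K_j)+o(1)$. Let $N\to\infty$ and then $J\to\infty$.\qed

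\appendix
\section{The second-order term}\label{sA}

\begin{lemma}
Let $1\le j'=j-J$ and $j\le n-h$. Let $\fm,\fm'$ be symmetric couplings bounded by $3r$. Then $Q(\fm)$ is a bounded function of time, and
\begin{equation}\label{QLip}
|Q(\fm)-Q(\fm')|(t)\le CJ\sup_{s\le t}e^{-cK_{j'}^2(t-s)}|\fm(s)-\fm'(s)|.
\end{equation}
For $|\nu-1|\le r$ and $t\ge1/K_{j'}$,
\begin{equation}\label{Qiso}
Q(\fm^\nu)(t)=\frac{r^2\fb_d\,J\log M}{3\nu^2}\,\partial_\nu\fm^\nu+O(1).
\end{equation}
The constants do not depend on $j$ or $J$.
\end{lemma}
\begin{proof}
Write $\fm=(\ba,\bc)$ and $\tau(v)=\bc(v,v)-\ba\nabla v$. Undoing the steps, we have $\cR^J(F_j^\circ,\zeta)[\phi]=\tilde P_{j'}\tau(v)$, where
\[
v=\phi+\sum_{j'<i\le j}\zeta_i-(P_{j+h}-P_{j'})\cI\tau(v).
\]
Expand $v=v^0+v^1+v^2+\cdots$ in powers of $\zeta$. The map $\sm$ involves only constant fields $\phi$, and first derivatives at $\phi=0$ along fields of frequency one. By translation invariance, the corresponding Taylor coefficients of $v^0-\phi$ and $\E v^2$ have frequency at most one. They also lie in the range of $P_{j+h}-P_{j'}$, so they vanish. Hence
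\[
gQ(\fm)=\sm\,\E\,\bc(v^1,v^1).
\]

\emph{Step 1. Fourier representation.} On the relevant frequencies, $P_{j+h}-P_{j'}$ has symbol $\vartheta(k)=1-\chi(|k|/K_{j'})$. Let $U_k(t,s)$ be the propagator of $-|k|^2-\vartheta(k)\ba_t(k)$. It satisfies $|U_k(t,s)|\le e^{-|k|^2(t-s)/2}$. At $\phi=0$, the modes of $v^1$ are $\sqrt g\,f_k$, where
\[
f_k(t)=|k|^\fa\int_0^tU_k(t,s)\big((\Pi_j-\Pi_{j'})\xi\big)_k\,\dif s,\qquad\E|f_k(t)|^2\le C|k|^{2\fa-2}.
\]
A field $Ve^{i\ell\cdot x}$ acting on $f_k$ creates $\cK_{k+\ell}f_k$ at frequency $k+\ell$, where
\[
\cK_kf(t)=-2i\vartheta(k)\int_0^tU_k(t,s)\,\PP_k\,\bc_s(V,f(s))\,k\,\dif s.
\]
Let $e_l$ be a coordinate vector, write $Q(\fm)=(Q^\ba,Q^\bc)$, and take $S=V\otimes e_l$. Evaluating the jets at $x=0$ gives
\begin{align}
Q^\bc(V,V)&=\sum_k\E\big[\bc(\cK_kf_k,\cK_{-k}f_{-k})+2\bc(\cK_k\cK_kf_k,f_{-k})\big],\label{Qc}\\
Q^\ba S&=i\sum_k\E\,\bc\big((\cK_{k+e_l}-\cK_{k-e_l})f_k,f_{-k}\big).\label{Qa}
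\end{align}
Only $K_{j'}/4\le|k|\le K_j$ contributes. In this range, $\cK_k$ and its derivatives of order $m\le2$ in $k$ have norm $C|V||k|^{-1-m}$ on $L^\infty_tL^2(\Omega)$. So each summand is $O(|k|^{2\fa-4})=O(|k|^{-d})$.

By Duhamel's formula, replacing $\fm$ by $\fm'$ changes each summand by at most
\[
C|k|^{-d}\sup_{s\le t}e^{-c|k|^2(t-s)}|\fm(s)-\fm'(s)|.
\]
Since $\sum|k|^{-d}\le CJ$ over this range, \eqref{QLip} follows.

\emph{Step 2. The isotropic case.} Let $\fm=\fm^\nu$. The modes $|k|<2K_{j'}$ contribute $O(1)$. For the others, $\vartheta=1$ near $k$. We may replace $f_k$ by the stationary Ornstein--Uhlenbeck process with
\[
\E[f_k(t-\sigma)\otimes f_{-k}(t)]=\frac{|k|^{2\fa-2}}{2\nu}e^{-\nu|k|^2\sigma}\PP_k.
\]
We may also extend the time integrals to infinity, and replace the difference in \eqref{Qa} by $2\partial_{k_l}\cK_k$. The resulting error is
\[
O\big(|k|^{-d}(|k|/K_j+e^{-c|k|^2t}+|k|^{-1})\big),
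\]
whose sum over $k$ is $O(1)$.

For constant $V$, the mode $k$ of $v^1$ has drift $-(\nu|k|^2+irV\cdot k)$. The two phases cancel in $\E[v^1_k\otimes v^1_{-k}]$, which therefore does not depend on $V$. So each summand of \eqref{Qc} vanishes. This is Galilean invariance.

For \eqref{Qa}, we have
\[
\cK_kf(t)=-ir\int_0^\infty e^{-\nu|k|^2\sigma}\PP_k\big[(f\cdot k)V+(V\cdot k)f\big]\dif\sigma,\qquad f=f(t-\sigma).
\]
Put $\hat k=k/|k|$. Differentiating in $k$ with $f$ fixed, and then taking $f\perp k$, gives
\[
2i\,\partial_{k_l}\cK_kf=2r\int_0^\infty e^{-\nu|k|^2\sigma}\Big(Sf-2(\hat k\cdot Sf)\hat k+(\tr S)f-2\nu|k|^2\sigma(\hat k\cdot S\hat k)f\Big)\dif\sigma.
\]
The summand of \eqref{Qa} is therefore the symmetric traceless part of
\[
\frac{r^2|k|^{-d}}{2\nu^2}\Big(S\PP_k-2(\hat k\otimes\hat k)S\PP_k+(\tr S-\hat k\cdot S\hat k)\PP_k\Big).
\]
The sum over $k$ differs from the integral by $O(1)$. On the sphere, $\hat k\otimes\hat k$ has mean $\mathrm{Id}/d$, and $(\hat k\cdot S\hat k)\,\hat k\otimes\hat k$ has mean $(S+S^{\mathsf T}+(\tr S)\mathrm{Id})/(d(d+2))$. So the symmetric traceless part of the mean of the bracket is that of $S$, multiplied by
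\[
1-\frac1d-\frac2d+\frac6{d(d+2)}=\frac{d-1}{d+2}.
\]
The radial integral is $J\log M+O(1)$. Thus, up to $O(1)$, $Q^\ba S$ is the traceless part of
\[
\frac{r^2(d-1)|\mathbb S^{d-1}|\,J\log M}{4(d+2)\nu^2}\,(S+S^{\mathsf T}),
\]
which is \eqref{Qiso}.
\end{proof}

\end{document}
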